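# The Martin boundary of the duals of $q$-deformed compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Central random walks on the dual of $G_q$ are considered, where $G$ is a simply connected semisimple compact Lie group and $0<q\le 1$. Under a Cramér condition, the Green function is evaluated uniformly up to the walls of the Weyl chamber, and the noncommutative Martin compactification is determined in every rank. For $q<1$ it is the same for all probability measures. Its boundary is a continuous field whose generic fibre is the quantum flag manifold, the other fibres being matrix bundles over partial flag manifolds. For $q=1$ the boundary is a sphere or a point.

*AMS 2020 Subject Classification: primary 60J50, 46L67; secondary 17B37, 60G50.*

## 1 Introduction

Tensor products of representations make the dual of a compact group, or of a compact quantum group, the state space of a random walk. The functions on this space form a product of matrix algebras, and the restriction of the walk to the centre is an ordinary Markov chain in a Weyl chamber. The boundaries of these walks are studied both in probability and in the theory of operator algebras.

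The subject goes back to Biane [B1]. In [B2] he proves an analogue of the Ney–Spitzer theorem [NS]: the Martin boundary of a sub-Markovian walk on the dual of $\mathrm{SU}(2)$ is the two-dimensional sphere. In [C], Collins identifies the *minimal* boundary with a sphere in higher rank, and treats an elementary central chain for $\mathrm{SU}(n)$. The full noncommutative compactification is not determined there.

For the deformations $G_q$, Izumi [I] finds that the Poisson boundary of the dual of $\mathrm{SU}_q(2)$ is the Podleś sphere. The Poisson boundary is now known to be the quantum flag manifold $G_q/T$, by [INT] for $\mathrm{SU}_q(n)$ and by [T] in general. In [NT1], Neshveyev and Tuset define the Martin boundary of a discrete quantum group and compute it for $\mathrm{SU}_q(2)$. Free orthogonal and free unitary quantum groups are treated in [VV], [VVV] and [MN]. To our knowledge, the Martin boundary of the dual of $G_q$ has not been computed in any rank $r\ge2$, even for $\mathrm{SU}_q(3)$.

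Commutative analogues are better understood. For symmetric spaces [GJT], [AJ] and affine buildings [RT], the Martin compactification is the Furstenberg compactification at the bottom of the spectrum, and otherwise the join of the Furstenberg and visual ones. For walks killed outside cones, see [DRTW].

In this paper we solve the problem for all $G$ and all $q\in\,]0,1]$. Let $\Lambda$ be the weight lattice, $\mathfrak a$ its real span and $\Lambda_+$ the set of dominant weights. Let $\chi_\lambda$ and $d(\lambda)$ be the character and the quantum dimension of the irreducible module $V_\lambda$. To a finite positive measure $\mu$ on $\Lambda_+$ we attach
$$\widehat\mu(x)=\sum_{\lambda}\mu(\lambda)\frac{\chi_\lambda(x)}{d(\lambda)}=\sum_{\beta\in\Lambda}p(\beta)e^{(\beta,x)},\qquad x\in\mathfrak a .$$
Convolution of measures corresponds to multiplication of these functions. We assume:

- **(H1)** *For every $\lambda$ there is $k$ with $\mu^{*k}(\lambda)>0$.*
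- **(H2)** *$\widehat\mu(0)\le1$, and $\widehat\mu$ is finite in a neighbourhood of $D=\{x:\widehat\mu(x)\le1\}$.*

If $q<1$, a probability measure satisfying (H1) has $\widehat\mu(0)<1$, and it satisfies (H2) if its support is finite. The case $\widehat\mu(0)=1$ is the bottom of the spectrum. In rank one, [NT1] needs a weaker moment condition than (H2).

Our starting point is an idea of Kurkova and Raschel [KR]. For walks absorbed at the axes of a quadrant, they write the Green function as a Cauchy integral and move the contour to a saddle point on the zero set of the kernel. When the direction approaches an axis, this point approaches a fixed point of the group of the walk. The integrand then becomes odd, and the distance to the axis appears as a factor. Here the Weyl group plays the part of that group. The resulting factor cancels from the Martin kernel of the central chain, but it survives in the noncommutative kernel when $q<1$, and there it determines the shape of the boundary.

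Section 2 expresses the Martin kernel through ratios of the Green function and isotypic projections. Section 3 gives the uniform asymptotic of the Green function (Theorem 4).

Section 4 describes the limits of the matrix algebras $B(V_\lambda)$ as $\lambda\to\infty$ (Theorem 8). Rank one is the subject of [NT1] and [VV]. Limits along a ray are studied in [BGN], under a conjecture on Clebsch–Gordan coefficients that is verified there for certain weights of $\mathrm{SU}(n)$. Lemma 9 is an unconditional estimate of this kind.

Section 5 contains the main result, Theorem 11. For $q<1$ and a probability measure, a boundary point records a direction in the chamber together with those coordinates of $\lambda$ that stay finite. For $\mathrm{SU}_q(3)$ these points form an arc, with a convergent sequence of isolated points attached to each end. The fibre over the arc is $C(\mathrm{SU}_q(3)/T)$. Over the point of index $m\geq 0$ in either sequence, it is the endomorphism algebra of a bundle of rank $m+1$ on a quantum projective plane.

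## 2 Analytic approach

### 2.1 A functional equation

**Notation.** We write $W$ for the Weyl group, $\Phi_+$ for the positive roots, $N=|\Phi_+|$, $\alpha_1,\dots,\alpha_r$ for the simple roots and $\rho$ for the half-sum of $\Phi_+$. The coordinates of $\lambda$ in the basis of fundamental weights $\omega_i$ are $\lambda_i$. We put $q=e^{-\hbar}$, and $q^\eta$ is the operator equal to $q^{(\eta,\beta)}$ on vectors of weight $\beta$. Our conventions for $U_q(\mathfrak g)$ are those of [NT2]:
$$\Delta(E_i)=E_i\otimes1+q^{\alpha_i}\otimes E_i,\qquad \Delta(F_i)=F_i\otimes q^{-\alpha_i}+1\otimes F_i,\qquad E_i^*=F_iq^{\alpha_i}.$$
Modules are finite-dimensional and unitary, with weights in $\Lambda$, and $v_\lambda\in V_\lambda$ is a unit highest weight vector. We use the following standard facts [NT2, Ch. 2].

Characters and tensor product multiplicities are those of $G$, and
$$d(\lambda)=\operatorname{Tr}_{V_\lambda}q^{\pm2\rho}=\prod_{\alpha\in\Phi_+}\frac{\sinh\hbar(\lambda+\rho,\alpha)}{\sinh\hbar(\rho,\alpha)}, \tag{1}$$
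which means $\dim V_\lambda$ if $q=1$. A module $U$ carries the states $\varphi_U=\operatorname{Tr}(q^{2\rho}\,\cdot)/d(U)$ and $\varphi'_U=\operatorname{Tr}(q^{-2\rho}\,\cdot)/d(U)$. The partial traces $\varphi_U\otimes\iota$ and $\iota\otimes\varphi'_{U'}$ send intertwiners of $U\otimes U'$ to intertwiners.

Let $\ell^\infty$ be the algebra of bounded families $x=(x_\lambda)$ with $x_\lambda\in B(V_\lambda)$. Let $c_0$ and $c_c$ be the ideals of null and of finitely supported families. Central elements are functions on $\Lambda_+$, and $\delta_0$ is the indicator of $0$. A family $x$ acts on every module, and $\Delta(x)$ denotes its action on tensor products. The *entries* of $X\in\ell^\infty\otimes B(U)$ are the elements $(\iota\otimes\omega)(X)$ with $\omega\in B(U)^*$.

Let $\Pi^\kappa_\beta(\lambda)$ be the projection of $V_\lambda\otimes V_\kappa$ onto its isotypic component of highest weight $\lambda+\beta$. It vanishes unless $\beta$ is a weight of $V_\kappa$. We call $\Pi^\kappa_\kappa\in\ell^\infty\otimes B(V_\kappa)$ a *Cartan projection*. By Schur's lemma,
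$$(\iota\otimes\varphi'_\kappa)\big(\Pi^\kappa_\beta(\lambda)\big)=[V_\lambda\otimes V_\kappa:V_{\lambda+\beta}]\,\frac{d(\lambda+\beta)}{d(\lambda)d(\kappa)}. \tag{2}$$

**Definition 1** ([B2], [NT1]). Let $\bar\lambda$ be the highest weight of the dual of $V_\lambda$. Put
$$P=\sum_\lambda\mu(\bar\lambda)(\varphi_\lambda\otimes\iota)\Delta,\qquad \mathcal G=\sum_{k\ge0}P^k,\qquad g=\mathcal G(\delta_0).$$
The Martin kernel is $K(x)=\mathcal G(x)g^{-1}$, for $x\in c_c$. The *Martin compactification* $\mathcal M$ is the C\*-algebra generated by $c_0$ and $K(c_c)$. The *Martin boundary* is $\mathcal M/c_0$.

Let $A(x)=\sum_w\operatorname{sgn}(w)e^{(w\rho,x)}=\prod_{\alpha\in\Phi_+}2\sinh\frac{(\alpha,x)}2$. For $y\in\Lambda$, let $\Gamma(y)$ be the sum over $k\geq 0$ of the coefficients of $e^{(y,x)}$ in $A\widehat\mu^{\,k}$. Thus, formally,
$$\big(1-\widehat\mu(x)\big)\sum_{y\in\Lambda}\Gamma(y)e^{(y,x)}=A(x),\qquad \Gamma(wy)=\operatorname{sgn}(w)\Gamma(y). \tag{3}$$
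Convergence is checked in Section 3.

**Lemma 2.** *The element $g$ is central, and $g(\lambda)=\Gamma(\lambda+\rho)/d(\lambda)>0$. Put $r_\beta(\lambda)=g(\lambda+\beta)/g(\lambda)$ if $\lambda+\beta\in\Lambda_+$, and $r_\beta(\lambda)=0$ otherwise. Then $K(c_c)$ is spanned by the entries of*
$$Z^\kappa=\Delta(g)(g^{-1}\otimes1)=\sum_\beta r_\beta\,\Pi^\kappa_\beta,\qquad\kappa\in\Lambda_+. \tag{4}$$

*Proof.* The element $(\varphi_{\bar\lambda}\otimes\iota)\Delta(\delta_0)$ is supported at $\lambda$, where it is the scalar $d(\lambda)^{-2}$. Hence $g(\lambda)=d(\lambda)^{-2}\sum_k\mu^{*k}(\lambda)$, which is positive by (H1). By Weyl's formula, the coefficient of $e^{(\lambda+\rho,x)}$ in $A\widehat\mu^{\,k}$ is $\mu^{*k}(\lambda)/d(\lambda)$.

Coassociativity gives $(P\otimes\iota)\Delta=\Delta P$. Therefore $\mathcal G\big((\iota\otimes\omega)\Delta(\delta_0)\big)=(\iota\otimes\omega)\Delta(g)$ for $\omega\in B(V_\kappa)^*$. On $V_\lambda\otimes V_\kappa$, the operator $\Delta(\delta_0)$ vanishes unless $\lambda=\bar\kappa$. In that case it projects onto a tensor of full rank. So the elements $(\iota\otimes\omega)\Delta(\delta_0)$ fill $B(V_{\bar\kappa})$. ∎

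### 2.2 The hypersurface $\widehat\mu=1$

The coefficients $p(\beta)$ are nonnegative and $W$-invariant. By (H1), their support generates $\Lambda$ as a semigroup. Hence $D$ is compact and convex, the Hessian of $\widehat\mu$ is positive definite on $D$, and the minimum of $\widehat\mu$ is attained only at $0$. Let $\mathbb T$ be the quotient of $\mathfrak a$ by $2\pi$ times the lattice dual to $\Lambda$, with its Haar probability. Then
$$\operatorname{Re}\widehat\mu(s+ix)<\widehat\mu(s)\qquad(s\in D,\ x\in\mathbb T\setminus\{0\}). \tag{5}$$

Let $\mathbb S$ be the unit sphere of $\mathfrak a$, and $\mathbb S_+$ its intersection with the closed chamber. If $\widehat\mu(0)<1$, the Gauss map of $\partial D=\{\widehat\mu=1\}$ is a diffeomorphism onto $\mathbb S$. We denote its inverse by $\theta\mapsto s(\theta)$. The support function $I(y)=\max_{x\in D}(y,x)$ is $W$-invariant and has gradient $s(y/|y|)$. If $\widehat\mu(0)=1$, we put $s=0$ and $I=0$.

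**Lemma 3.** *Suppose $\widehat\mu(0)<1$. For each root $\alpha$, the function $(\alpha,s(\theta))$ is the product of $(\alpha,\theta)$ and a smooth positive function on $\mathbb S$.*

*Proof.* Let $s=s(\theta)$, and let $s'=s-(s,\alpha^\vee)\alpha$ be its reflection. By invariance, $\partial_\alpha\widehat\mu(s')=-\partial_\alpha\widehat\mu(s)$. Hence
$$2|\nabla\widehat\mu(s)|\,(\alpha,\theta)=\partial_\alpha\widehat\mu(s)-\partial_\alpha\widehat\mu(s')=(s,\alpha^\vee)\int_0^1\partial_\alpha^2\widehat\mu\big(s'+t(s-s')\big)\,dt .$$
The integral is smooth and positive. ∎

## 3 Asymptotic of the Green function

**Notation.** For $y\ne0$ we put $R=|y|$, $\theta=y/R$ and $\pi(y)=\prod_{\alpha\in\Phi_+}(\alpha,y)$. We put $\sigma=(\dim G-1)/2$ if $\widehat\mu(0)<1$, and $\sigma=\dim G-2$ if $\widehat\mu(0)=1$.

**Theorem 4.** *There is a continuous function $c>0$ on $\mathbb S_+$ such that, with $y=\lambda+\rho$ and uniformly in $\lambda\in\Lambda_+$,*
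$$g(\lambda)=\frac{\dim V_\lambda}{d(\lambda)}\,R^{-\sigma}e^{-I(y)}\big(c(\theta)+O(1/R)\big).$$

The theorem rests on the following expansion, whose proof is given after it.

**Lemma 5.** *There are smooth functions $b_k$ on $\mathbb S$ such that, for every $m$ and uniformly in $y\in\Lambda\setminus\{0\}$,*
$$\Gamma(y)=R^{N-\sigma}e^{-I(y)}\Big(\sum_{k<m}b_k(\theta)R^{-k}+O(R^{-m})\Big). \tag{6}$$
*Moreover, $b_0/\pi$ extends to a continuous function without zeros.*

*Proof of Theorem 4.* Apply (6) to $jy$ and $jwy$, and let the integer $j$ tend to infinity. By (3), $b_k(w\theta)=\operatorname{sgn}(w)b_k(\theta)$ for lattice directions, and so for all $\theta$. Each $b_k$ therefore vanishes on all the walls. Dividing successively by the positive roots, we find that $b_k/\pi$ is smooth.

For $y=\lambda+\rho$ we have $\pi(\theta)\ge\pi(\rho)R^{-N}$. So for $m=N+1$ the remainder in (6) is $O(\pi(\theta)/R)$, and
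$$\Gamma(y)=\pi(y)R^{-\sigma}e^{-I(y)}\big((b_0/\pi)(\theta)+O(1/R)\big).$$
We conclude by Lemma 2 and the formula $\dim V_\lambda=\pi(y)/\pi(\rho)$. The function $c$ has no zero, and it is positive because $g$ is. ∎

### 3.1 Proof of Lemma 5 in the case $\widehat\mu(0)<1$

Let $p_t(y)\ge0$ be the coefficient of $e^{(y,x)}$ in $e^{t(\widehat\mu-1)}$. The series defining $\Gamma$ converges absolutely, and
$$\Gamma(y)=\sum_w\operatorname{sgn}(w)\int_0^\infty p_t(y-w\rho)\,dt .$$
Put $s=s(\theta)$ and $v=|\nabla\widehat\mu(s)|$. Bounding one term of the series $e^{t(\widehat\mu-1)}$ by its sum at $s\pm\eta\theta$, we get, for small $\eta>0$,
$$e^{I(y)}p_t(y-w\rho)\le C\exp\big(\pm\eta(vt-R)+C\eta^2t\big).$$
Hence the ranges $vt\le R/2$ and $vt\ge2R$ contribute an exponentially small amount to $e^{I(y)}\Gamma(y)$.

In the remaining range, put $t=Ru/v$ and use Cauchy's formula on the torus $s+i\mathbb T$. By (5), values of $x$ outside a fixed neighbourhood of $0$ also contribute an exponentially small amount. Up to such errors,
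$$e^{I(y)}\Gamma(y)=\frac Rv\iint\zeta(u,x)A(s+ix)e^{R\Psi(u,x)}\,du\,dx,\qquad \Psi=\frac uv\big(\widehat\mu(s+ix)-1\big)-i(\theta,x).$$
Here $\zeta$ is a smooth cut-off with compact support in $u>0$, equal to $1$ near $[1/2,2]\times\{0\}$.

We have $\operatorname{Re}\Psi\le0$. By (5), the only critical point is $(1,0)$, where $\Psi=0$. With $H=\widehat\mu''(s)/v$, the determinant of $-\Psi''$ there is $\det H\cdot(\theta,H^{-1}\theta)>0$.

Under these conditions, the stationary phase theorem for complex phases [H, Thm 7.7.5] expands the integral in the powers $R^{-(r+1)/2-k}$, uniformly in $\theta$. Its coefficients are explicit in the derivatives of the phase and the amplitude at the critical point, so they are smooth in $\theta$. The first one is the amplitude times $\det(-\Psi''/2\pi)^{-1/2}$, up to a constant.

Since $\sigma-N=(r-1)/2$, this gives (6), with $b_0(\theta)$ equal to $A(s(\theta))$ times a continuous function without zeros. By Lemma 3, $A(s(\theta))/\pi(\theta)$ is continuous and positive. ∎

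### 3.2 Proof of Lemma 5 in the case $\widehat\mu(0)=1$

Now $1-\widehat\mu(ix)=H(x)+O(|x|^3)$, where $H$ is a positive definite $W$-invariant quadratic form. For $t<1$, write the $y$-th Fourier coefficient of $A(ix)/(1-t\widehat\mu(ix))$ as an integral, and average the integrand over $W$. The numerator becomes $O(|x|^2)$, so we may let $t\uparrow1$ by dominated convergence. Thus $\Gamma(y)$ is finite, and it is the $y$-th Fourier coefficient of
$$f(x)=\frac{A(ix)}{1-\widehat\mu(ix)}.$$
For $r=1$ this is a principal value, and for $r\geq 2$ the function $f$ is bounded.

By (5), $f$ is smooth outside $0$. Near $0$, for every $M\geq 2$, it is the sum of $f_0+\dots+f_{M-1}$ and a function of class $C^{M-2}$. Here $f_k$ is smooth outside $0$ and homogeneous of degree $N-2+k$.

The Fourier transform of $f_k$ is smooth outside $0$ and homogeneous of degree $2-r-N-k$ [H, Thms 7.1.16 and 7.1.18]. A cut-off near $0$ changes it, at infinity, by a rapidly decreasing function. Taking $M$ large gives (6).

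Finally $f_0(x)=\int_0^\infty\pi(ix)e^{-tH(x)}dt$. The transform of $\pi e^{-H}$ is a Gaussian times an anti-invariant polynomial of degree $N$, which must be a nonzero multiple of $\pi$. Integrating in $t$, we find that $b_0(\theta)$ is a nonzero multiple of $\pi(\theta)H^*(\theta)^{1-\dim G/2}$, where $H^*$ is the dual form. ∎

### 3.3 Limits of the ratios

Let $\overline{\mathbb N}=\{0,1,\dots,\infty\}$. We identify $\Lambda_+$ with $\mathbb N^r\subset\overline{\mathbb N}^r$, and put $Y=\overline{\mathbb N}^r\setminus\mathbb N^r$. To $n\in Y$ we attach
$$J=\{i:n_i<\infty\},\qquad \nu=\sum_{i\in J}n_i\omega_i,\qquad \varpi=\sum_{\alpha\in\Phi_+\setminus\Phi_J}\alpha=2\rho-2\rho_J .$$
Here $\Phi_J$ is the set of positive roots spanned by the $\alpha_j$ with $j\in J$, and $\rho_J$ is its half-sum. Note that $(\varpi,\alpha_i)$ is zero for $i\in J$ and positive otherwise.

If $\widehat\mu(0)<1$, let $\overline\Lambda$ be the closure of $\Lambda_+$ in $\overline{\mathbb N}^r\times\mathbb S_+$, under the embedding $\lambda\mapsto(\lambda,(\lambda+\rho)/|\lambda+\rho|)$. Its boundary is
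$$\Omega=\{(n,\theta)\in Y\times\mathbb S_+:\ (\theta,\alpha_j)=0\text{ for all }j\in J\}.$$
If $\widehat\mu(0)=1$, let $\overline\Lambda=\overline{\mathbb N}^r$. In both cases a boundary point $\xi$ determines $n$ and $s$. By Lemma 3, $s$ is dominant and orthogonal to the $\alpha_j$ with $j\in J$.

Put $\ell(t)=\log\frac{\sinh\hbar t}{\hbar t}$, with $\ell=0$ if $q=1$, and
$$F_\xi(y)=(y,s+\hbar\varpi)+\sum_{\alpha\in\Phi_J}\ell\big((y,\alpha)\big).$$

**Corollary 6.** *Each $r_\beta$ extends continuously to $\overline\Lambda$. At a boundary point $\xi$ it vanishes unless $(\nu+\beta)_j\ge0$ for all $j\in J$, and in that case*
$$r_\beta(\xi)=\exp\big(F_\xi(\nu+\rho)-F_\xi(\nu+\rho+\beta)\big). \tag{7}$$

*Proof.* Use Theorem 4 and (1). As $\lambda\to\xi$, we have $I(y+\beta)-I(y)\to(\beta,s)$. A root $\alpha\notin\Phi_J$ has $(\lambda,\alpha)\to\infty$, so it contributes the factor $e^{-\hbar(\beta,\alpha)}$. For $\alpha\in\Phi_J$, eventually $(\lambda,\alpha)=(\nu,\alpha)$. ∎

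## 4 Explicit form of the algebras at infinity

Let $\mathcal O$ be the Hopf \*-algebra of matrix coefficients of $G_q$, with coproduct $\Delta_{\mathcal O}$, counit $\epsilon$ and antipode $S$. On its completion $C(G_q)$, the Haar state $h$ is faithful and $\epsilon$ is continuous; this is the coamenability of $G_q$ [NT2, §2.7].

A module $U$ gives a unitary $u^U=\sum u_{ab}\otimes|a\rangle\langle b|\in\mathcal O\otimes B(U)$, and $u^{U\otimes U'}=u^U_{12}u^{U'}_{13}$. The adjoint coaction is $\operatorname{ad}(x)=(u^U)^*(1\otimes x)u^U$. An intertwiner $X$ of $U\otimes U'$ satisfies
$$(\operatorname{ad}\otimes\iota)(X)=u^{U'}_{13}\,X_{23}\,(u^{U'}_{13})^*. \tag{8}$$
The tensor product of a highest and a lowest weight vector of irreducible modules is cyclic, in either order. So if $U$ is irreducible with highest weight vector $v$, then
$$\text{each of the families }(u_{av}u_{bv}^*)_{a,b}\text{ and }(u_{va}^*u_{vb})_{a,b}\text{ is linearly independent.} \tag{9}$$

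Fix $n\in Y$. Let $L$ be the Levi quantum subgroup generated by $T$ and the $E_j,F_j$ with $j\in J$, and let $\operatorname{res}:\mathcal O\to\mathcal O(L)$ be the restriction. Statements (8) and (9) hold for $L$ too. Let $V^J_\eta$ be the irreducible $L$-module of highest weight $\eta$. We put $V=V^J_\nu$, with adjoint coaction $\operatorname{ad}_L$ and unit highest weight vector $v$. Let $\Pi^\kappa_\beta(n)$ be the projection of $V\otimes V_\kappa$ onto its $L$-isotypic component of highest weight $\nu+\beta$.

**Definition 7.** The algebra $\mathcal F\subset\ell^\infty$ is the C\*-algebra generated by $c_0$, $C(\overline{\mathbb N}^r)$ and the entries of all the $\Pi^\kappa_\beta$. The algebra $\mathcal A_n$ is the closure in $C(G_q)\otimes B(V)$ of
$$\mathcal I_n=\big\{z\in\mathcal O\otimes B(V):\ \big((\iota\otimes\operatorname{res})\Delta_{\mathcal O}\otimes\iota\big)(z)=(\iota\otimes\operatorname{ad}_L)(z)\big\}.$$

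Thus $\mathcal A_n$ is the algebra of sections of the bundle over $G_q/L$ with fibre $B(V)$. For $n=(\infty,\dots,\infty)$ it is $C(G_q/T)$. One may regard $\mathcal F$ as a quantum Furstenberg compactification.

**Theorem 8.** *For each $n\in Y$ there is a surjective $G_q$-equivariant \*-homomorphism $\Theta_n:\mathcal F\to\mathcal A_n$ with the following properties. It vanishes on $c_0$, it is evaluation at $n$ on $C(\overline{\mathbb N}^r)$, and*
$$(\Theta_n\otimes\iota)(\Pi^\kappa_\beta)=u^\kappa_{13}\,\Pi^\kappa_\beta(n)_{23}\,(u^\kappa_{13})^*, \tag{10}$$
$$\lim_{\lambda\to n}\|x_\lambda\|=\|\Theta_n(x)\|\qquad(x\in\mathcal F). \tag{11}$$
*Moreover, $\mathcal F$ is generated by $c_0$, $C(\overline{\mathbb N}^r)$ and the entries of the Cartan projections.*

The proof occupies the next three subsections.

### 4.1 Tensor products near a face of the chamber

We call $(\varpi,\beta)$ the *degree* of a weight $\beta$. The subspace of top degree of $V_\lambda$ is $V^J_\lambda$. Let $Q_\lambda$ be the projection onto it, and $Q=(Q_\lambda)\in\ell^\infty$. For $\lambda$ near $n$, the weight $\lambda-\nu$ is orthogonal to $\Phi_J$. We then identify $V^J_\lambda$ with $V$, by a unitary that commutes with the $E_j,F_j$ and shifts weights by $\lambda-\nu$.

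**Lemma 9.** *Let $U$ be a module, and let $\lambda\to n$.*

1. *Eventually $[V_\lambda\otimes U:V_{\lambda+\beta}]=[V\otimes U:V^J_{\nu+\beta}]$ for all $\beta$.*
2. *On $V_\lambda\otimes U$, we have $\|\Delta(Q)-Q_\lambda\otimes1\|\to0$.*
3. *$\|\Pi^\kappa_\beta(\lambda)(Q_\lambda\otimes1)-\Pi^\kappa_\beta(n)\|\to0$, the second operator being extended by zero.*

*Proof.* (1) The Brauer–Klimyk formula reads $\chi_\lambda\chi_U=\sum_\beta\dim U[\beta]\,\chi_{\lambda+\beta}$, where Weyl's formula defines the terms with nondominant index. Eventually each $\lambda+\beta+\rho$ is positive on $\Phi_+\setminus\Phi_J$. The Weyl group $W_J$ of $L$ preserves this set of roots, so an element of $W_J$ brings $\lambda+\beta+\rho$ into the closed chamber. As $W_J$ fixes $\rho-\rho_J$ and $\lambda-\nu$, the signs and cancellations are those of the same formula for $L$.

(2) Let $1_b$ be the projection of $U$ onto its part $U_b$ of degree $b$, and put $t_b=\operatorname{Tr}(q^{-2\rho}1_b)$. Let $p_a$ be the projection of $V_\lambda\otimes U$ onto the sum of the components $V_{\lambda+\beta}$ with $\beta$ of degree $a$. Define
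$$m_{ab}=\frac1{\dim V}\operatorname{Tr}\big(p_a\,(Q_\lambda\otimes q^{-2\rho}1_b)\big).$$
Then $m_{ab}\ge C^{-1}\|p_a(Q_\lambda\otimes1_b)\|^2$, with $C$ independent of $\lambda$. Clearly $\sum_am_{ab}=t_b$.

Next, $(\iota\otimes\operatorname{Tr}(q^{-2\rho}\,\cdot))(p_a)$ is a scalar, computed as in (2), and this scalar is $\sum_bm_{ab}$. Let $d_J=\operatorname{Tr}q^{-2\rho_J}$ be the quantum dimension for $L$. By (1),
$$\frac{d(\lambda+\beta)}{d(\lambda)}\longrightarrow e^{\hbar(\varpi,\beta)}\,\frac{d_J(\nu+\beta)}{d_J(\nu)} .$$
With part (1) of the lemma, this gives
$$\sum_bm_{ab}\longrightarrow e^{\hbar a}\,\frac{d_J(V\otimes U_a)}{d_J(V)}=e^{\hbar a}d_J(U_a)=t_a .$$
The two marginals of $(m_{ab})$ thus have the same limit, so $\sum_{a,b}(a-b)m_{ab}\to0$. But $m_{ab}=0$ for $b>a$, because the range of $p_a$ has degrees at most $(\varpi,\lambda)+a$. Hence $m_{ab}\to0$ for all $a\ne b$, and $\|(1-p_b)(Q_\lambda\otimes1_b)\|\to0$.

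The range of $p_b(Q_\lambda\otimes1_b)$ has the top degree in the range of $p_b$, so it lies in the range of $\Delta(Q)$. Therefore $\|(1-\Delta(Q))(Q_\lambda\otimes1)\|\to0$. By part (1), the projections $\Delta(Q)$ and $Q_\lambda\otimes1$ eventually have the same finite rank. The last norm is then the norm of their difference.

(3) The projection $\Delta(Q)$ commutes with $L$. On its range, $\Pi^\kappa_\beta(\lambda)$ is the $L$-isotypic projection of highest weight $\lambda+\beta$. Hence
$$\Pi^\kappa_\beta(\lambda)\,\Delta(Q)\,(Q_\lambda\otimes1)=\Delta(Q)\,\Pi^\kappa_\beta(n),$$
and part (2) applies. ∎

### 4.2 Construction of $\Theta_n$ and convergence of norms

By Lemma 9(3) and its adjoint, every generator $x$ of $\mathcal F$ has two properties as $\lambda\to n$: the commutator $[Q_\lambda,x_\lambda]$ tends to $0$, and $Q_\lambda x_\lambda Q_\lambda$ converges in $B(V)$. These properties pass to products and to norm limits. So
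$$\tau(x)=\lim_{\lambda\to n}Q_\lambda x_\lambda Q_\lambda$$
defines a \*-homomorphism $\mathcal F\to B(V)$, with $(\tau\otimes\iota)(\Pi^\kappa_\beta)=\Pi^\kappa_\beta(n)$.

By (8), the coaction $\operatorname{ad}$, applied to each $x_\lambda$, maps $\mathcal F$ into the minimal tensor product $C(G_q)\otimes\mathcal F$. We put $\Theta_n=(\iota\otimes\tau)\operatorname{ad}$. This map is equivariant and satisfies (10). Applying (8) for $L$ to $\Pi^\kappa_\beta(n)$ shows that the entries of (10) lie in $\mathcal I_n$. Hence $\Theta_n(\mathcal F)\subset\mathcal A_n$.

We now prove (11), by a standard use of coamenability. For $x\in\mathcal F$, the average $\mathbb E(x)=(h\otimes\iota)\operatorname{ad}(x)$ is a central element of $\mathcal F$. Since $\tau(\mathbb E(x))$ exists, $\mathbb E(x)(\lambda)$ has a limit $\psi(x)$ at $n$, and $(h\otimes\iota)\Theta_n(x)=\psi(x)1$. As $h$ is faithful,
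$$\ker\Theta_n=\{x:\psi(x^*x)=0\}.$$

Take an ultrafilter on $\Lambda_+$ converging to $n$. The limit of $\|x_\lambda\|$ along it is a C\*-seminorm on $\mathcal F$. Let $\varrho$ be the corresponding quotient map.

- If $\varrho(x)=0$, then $\psi(x^*x)=0$, because $\mathbb E(x^*x)(\lambda)\le\|x_\lambda\|^2$.
- If $\psi(x^*x)=0$, then $(h\otimes\varrho)\operatorname{ad}(x^*x)=0$. By faithfulness $(\iota\otimes\varrho)\operatorname{ad}(x)=0$, and applying $\epsilon\otimes\iota$ gives $\varrho(x)=0$.

So $\varrho$ and $\Theta_n$ have the same kernel, and therefore $\|\varrho(x)\|=\|\Theta_n(x)\|$. The ultrafilter being arbitrary, (11) follows.

### 4.3 The range of $\Theta_n$

Let $\mathcal C$ be the unital \*-algebra generated by the entries of the Cartan projections. By (8), $\operatorname{ad}(\mathcal C)\subset\mathcal O\otimes\mathcal C$.

**Lemma 10.** *We have $\Theta_n(\mathcal C)=\mathcal I_n$.*

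*Proof.* Put $\mathcal B=\Theta_n(\mathcal C)$ and $\mathcal D=\tau(\mathcal C)=(\epsilon\otimes\iota)(\mathcal B)$.

*Step 1: $\mathcal B$ contains $\mathcal O(G_q/L)\otimes1$.* Let $\kappa_j=0$ for all $j\in J$. Then $\Pi^\kappa_\kappa(n)=1\otimes|v_\kappa\rangle\langle v_\kappa|$. By (10), $\mathcal B$ contains the elements $u_{av_\kappa}u_{bv_\kappa}^*\otimes1$.

These elements span $\mathcal O(G_q/L)\otimes 1$ as $\kappa$ varies. This is Stokman's theorem [S], and here it follows from a count. By (9), for fixed $\kappa$ they span a copy of $V_\kappa\otimes V_\kappa^*$. An irreducible module $U$ occurs in it $[V_\kappa\otimes U:V_\kappa]$ times. By Lemma 9(1), this number is $\dim U^L$ when the remaining coordinates of $\kappa$ are large. By the Peter–Weyl theorem, that is the multiplicity of $U$ in $\mathcal O(G_q/L)$.

*Step 2: $\mathcal D=B(V)$.* The range of $\Pi^\rho_\rho(n)$ is the $L$-module $M$ generated by $v\otimes v_\rho$. The space $V'=\{w\in V:w\otimes v_\rho\in M\}$ is graded by weights and stable under the $E_j$, $j\in J$.

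Suppose $V'\ne\mathbb Cv$, and choose in $V'$ a weight vector $w\notin\mathbb Cv$ of maximal weight. Some $E_jw$ is nonzero, hence proportional to $v$. So $w\otimes v_\rho$ has weight $\nu+\rho-\alpha_j$. This weight space of $M$ is spanned by $F_jv\otimes q^{-\alpha_j}v_\rho+v\otimes F_jv_\rho$, and $F_jv_\rho\ne0$. This is a contradiction, so $V'=\mathbb Cv$.

If $x$ commutes with $\mathcal D$, then $x\otimes1$ preserves $M$, so $xv\in\mathbb Cv$. The same holds for $x^*$. By the bicommutant theorem, $|v\rangle\langle v|\in\mathcal D$. By (8) for $L$, the algebra $\mathcal D$ is stable under $\operatorname{ad}_L$. Since
$$\operatorname{ad}_L(|v\rangle\langle v|)=\sum_{a,b} u_{va}^*u_{vb}\otimes|a\rangle\langle b|,$$
statement (9) shows that $\mathcal D$ contains all the matrix units.

*Step 3.* We conclude by the usual argument for relative Hopf modules [Ta], in Sweedler's notation. If $z=\sum b\otimes x\in\mathcal B$, then $(\Delta_{\mathcal O}\otimes\iota)(z)\in\mathcal O\otimes\mathcal B$. Hence
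$$1\otimes(\epsilon\otimes\iota)(z)=\sum S(b_{(1)})b_{(2)}\otimes x\in(\mathcal O\otimes1)\mathcal B .$$
By Step 2, $(\mathcal O\otimes1)\mathcal B=\mathcal O\otimes B(V)$.

Write $\operatorname{ad}_L(x)=\sum x_{(-1)}\otimes x_{(0)}$, and let $h_L$ be the Haar state of $L$. Define
$$\mathcal E(b\otimes x)=\sum b_{(1)}\,h_L\big(\operatorname{res}(b_{(2)})S(x_{(-1)})\big)\otimes x_{(0)} .$$
For $z\in\mathcal I_n$ and $a\in\mathcal O$, the equation defining $\mathcal I_n$ and the antipode identity give
$$\mathcal E\big((a\otimes1)z\big)=(a^\natural\otimes1)z,\qquad a^\natural=\sum a_{(1)}h_L(\operatorname{res}a_{(2)})\in\mathcal O(G_q/L).$$
Now write any $z\in\mathcal I_n$ as $\sum_i(a_i\otimes1)z_i$ with $z_i\in\mathcal B$. Then $z=\mathcal E(z)=\sum_i(a_i^\natural\otimes1)z_i$, which lies in $\mathcal B$ by Step 1. ∎

*End of the proof of Theorem 8.* Lemma 10 gives surjectivity. Let $x\in\mathcal F$ and $\eta>0$. By Lemma 10 and (11), each $n\in Y$ has a neighbourhood on which $\|x_\lambda-z_\lambda\|<\eta$ for some $z\in\mathcal C$. Finitely many of these neighbourhoods cover all but finitely many points of $\overline{\mathbb N}^r$. A partition of unity then approximates $x$ within $\eta$ by an element of $c_c+C(\overline{\mathbb N}^r)\,\mathcal C$. ∎

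## 5 The Martin compactification

Let $\mathcal A$ be the C\*-algebra generated by $\mathcal F$ and $C(\overline\Lambda)$. Let $\xi$ be a boundary point of $\overline\Lambda$ lying over $n$. For a finite sum $x=\sum f_ix_i$, with $f_i\in C(\overline\Lambda)$ and $x_i\in\mathcal F$, put $\Theta_\xi(x)=\sum f_i(\xi)\Theta_n(x_i)$. By (11),
$$\lim_{\lambda\to\xi}\|x_\lambda\|=\|\Theta_\xi(x)\|. \tag{12}$$
So $\Theta_\xi$ is well defined, and it extends to a surjection $\mathcal A\to\mathcal A_n$ satisfying (12). It follows that $\|\Theta_\xi(x)\|$ is continuous in $\xi$, and that its maximum is the norm of $x$ in $\mathcal A/c_0$. In other words, $\mathcal A/c_0$ is a continuous field with fibres $\mathcal A_n$.

By (4) and Corollary 6, $\mathcal M\subset\mathcal A$, and the Martin kernel has the boundary values
$$(\Theta_\xi\otimes\iota)(Z^\kappa)=u^\kappa_{13}\Big(\sum_\beta r_\beta(\xi)\,\Pi^\kappa_\beta(n)\Big)_{23}(u^\kappa_{13})^*, \tag{13}$$
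with $r_\beta(\xi)$ given by (7).

**Theorem 11.** *Assume (H1) and (H2).*

1. *Let $q<1$ and $\widehat\mu(0)<1$, which includes the case of a probability measure. Then $\mathcal M$ is generated by $\mathcal F$ and the continuous functions of $(\lambda+\rho)/|\lambda+\rho|$. In particular it does not depend on $\mu$. The Martin boundary is a continuous field over $\Omega$, with fibre $\mathcal A_n$ at $(n,\theta)$.*
2. *Let $q<1$ and $\widehat\mu(0)=1$. Then $\mathcal M=\mathcal F$, and the Martin boundary is a continuous field over $Y$, with fibre $\mathcal A_n$ at $n$.*
3. *Let $q=1$. If $\widehat\mu(0)<1$, the Martin boundary is equivariantly isomorphic to the algebra of continuous functions on the unit sphere of the Lie algebra of $G$. If $\widehat\mu(0)=1$, it is $\mathbb C$.*

### 5.1 Case $q<1$

Assertions 1 and 2 both say that $\mathcal M=\mathcal A$. We deduce this from two lemmas.

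**Lemma 12.** *For every $\kappa\in\Lambda_+$, the function $r_\kappa$ and the entries of $\Pi^\kappa_\kappa$ belong to $\mathcal M$.*

*Proof.* We first show that $r_\kappa$ is asymptotically the smallest eigenvalue of $Z^\kappa$. Fix a boundary point $\xi$, and let $y$ satisfy $(y,\alpha_j)>0$ for all $j\in J$. We claim that $\partial_{\alpha_i}F_\xi(y)>0$ for every $i$. The function $\ell$ is even and strictly convex, and $0<\ell'<\hbar$ on $]0,\infty[$.

For $i\in J$, the function $F_\xi$ is invariant under the reflection in $\alpha_i$ and strictly convex along $\alpha_i$, which proves the claim. For $i\notin J$, we have $(\alpha,\alpha_i)\le0$ for all $\alpha\in\Phi_J$. So
$$\partial_{\alpha_i}F_\xi(y)\ge(\alpha_i,s)+\hbar(\alpha_i,\varpi+2\rho_J)\ge2\hbar(\alpha_i,\rho)>0 .$$

Let $\beta\ne\kappa$ be a weight of $V_\kappa$ with $r_\beta(\xi)\ne0$. Then $\kappa-\beta$ is a nonempty sum of simple roots. The claim applies on the segment from $\nu+\rho+\beta$ to $\nu+\rho+\kappa$, so (7) gives $r_\kappa(\xi)<r_\beta(\xi)$. By compactness there is $\eta>0$ such that, for all $\lambda$ outside a finite set,
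$$r_\kappa(\lambda)\le(1-\eta)\,r_\beta(\lambda)\qquad\text{whenever }\beta\ne\kappa\text{ and }\Pi^\kappa_\beta(\lambda)\ne0. \tag{14}$$
By Corollary 6, $r_\kappa$ is bounded below by a positive constant. Hence $Z^\kappa$ is invertible in $\mathcal M\otimes B(V_\kappa)$. Note that $\mathcal M$ is unital, as $K(\delta_0)=1$.

The element $z_m=(\iota\otimes\varphi'_\kappa)\big((Z^\kappa)^{-m}\big)$ belongs to $\mathcal M$. By (2) it is central, and $z_m(\lambda)$ is a convex combination of the numbers $r_\beta(\lambda)^{-m}$. The weight of $\beta=\kappa$ is at least $1/d(\kappa)$, because $d(\lambda+\kappa)\ge d(\lambda)$. Outside the finite set, we therefore have
$$r_\kappa\le z_m^{-1/m}\le d(\kappa)^{1/m}r_\kappa .$$
As $c_c\subset\mathcal M$, this proves $r_\kappa\in\mathcal M$. Finally, by (14), $\big(r_\kappa(Z^\kappa)^{-1}\big)^m$ converges to $\Pi^\kappa_\kappa$, uniformly outside the same finite set. ∎

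**Lemma 13.** *The functions $r_\kappa$, $\kappa\in\Lambda_+$, separate the boundary points of $\overline\Lambda$.*

*Proof.* Put $x_\alpha=(\nu+\rho,\alpha)$. Formula (7) reads
$$r_\kappa(\xi)=e^{-(\kappa,\,s+2\hbar\rho)}\prod_{\alpha\in\Phi_J}\Big(1+\frac{(\kappa,\alpha)}{x_\alpha}\Big)\frac{1-q^{2x_\alpha}}{1-q^{2x_\alpha+2(\kappa,\alpha)}} .$$
Replace $\kappa$ by $m\kappa$, with $\kappa$ regular, and let $m\to\infty$. The exponential rate determines $(\kappa,s)$ for every regular $\kappa$. It thus determines $s$, and also $\theta$ when $\widehat\mu(0)<1$.

Once the exponential is removed, what remains is a polynomial in $m$ up to $o(1)$. So the polynomial
$$\kappa\mapsto\prod_{\alpha\in\Phi_J}\big(1+(\kappa,\alpha)/x_\alpha\big)$$
is determined up to a constant factor. Its linear factors give $\Phi_J$ and the numbers $x_\alpha$, hence $n$. ∎

By these lemmas and the Stone–Weierstrass theorem, $\mathcal M$ contains $C(\overline\Lambda)$. It also contains $c_0$ and the entries of the Cartan projections. By the last assertion of Theorem 8, it contains $\mathcal F$. So $\mathcal M=\mathcal A$, which proves assertions 1 and 2.

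### 5.2 Case $q=1$

Now $r_\beta(\xi)=e^{-(\beta,s)}$ whenever $\Pi^\kappa_\beta(n)\neq 0$. View $\mathfrak a$ as a subspace of $i\,\mathrm{Lie}(G)$. Since $s$ is orthogonal to $\Phi_J$, it acts by a scalar on each irreducible $L$-module. Hence
$$\sum_\beta r_\beta(\xi)\Pi^\kappa_\beta(n)=1\otimes e^{-s}.$$
By (13), the entries of $Z^\kappa$ are mapped by $\Theta_\xi$ to scalar functions on $G$, namely the matrix coefficients of $k\mapsto\exp(-\mathrm{Ad}_k\,s)$ in $V_\kappa$.

By (12), $\mathcal M/c_0$ is therefore the C\*-algebra generated by the matrix coefficients of $\exp(-X)$, viewed as functions on the compact set
$$\Sigma=\{\mathrm{Ad}_k\,s(\theta):k\in G,\ \theta\in\mathbb S_+\}.$$
These functions separate points, because the exponential is injective on self-adjoint operators. Thus $\mathcal M/c_0=C(\Sigma)$.

If $\widehat\mu(0)=1$, then $\Sigma=\{0\}$. Otherwise, by Lemma 3, $s(\mathbb S_+)$ is the part of $\partial D$ in the closed chamber. Every adjoint orbit meets this chamber exactly once. So every ray from the origin meets $\Sigma$ exactly once, and radial projection identifies $\Sigma$ with the unit sphere. This completes the proof of Theorem 11. ∎

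**Remark 14.** Let $q<1$ and $\widehat\mu(0)<1$. The Martin kernels of the central chain are multiples of the functions $(\iota\otimes\varphi'_\kappa)(Z^\kappa)$. By (2), (7) and Lemma 9(1), these converge to $\chi_\kappa(-s(\theta))/d(\kappa)$ as $\lambda\to(n,\theta)$. The Martin boundary of the central chain is thus $\mathbb S_+$. For $\mathrm{SU}(3)$ it is an arc, like the boundary found in [KR].

On the other hand, by (12), the $G_q$-invariant part of $\mathcal M/c_0$ is $C(\Omega)$, and $\Omega$ has infinitely many connected components when $r\ge2$. So in higher rank the invariant part of the Martin boundary is strictly larger than the boundary of the central chain. In particular, the Martin boundary is not equivariantly isomorphic to $C(G_q/T)\otimes C(\mathbb S_+)$. For $r=1$, the set $\Omega$ is a point, and we recover the Podleś sphere of [NT1].
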